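# From the Electron Gas to the Zero-Point Energy of Wigner Crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a "zero-point energy" $Z$ for the infinite ground states of classical jellium. It is half the sum of the phonon frequencies per particle, and it makes sense without any periodicity. We prove that its minimum $\zeta$ is achieved, bound it in terms of the plasma frequency in dimension three, and compute it in dimension two.

The motivation is the low-density expansion of the quantum electron gas, predicted by Wigner in the 1930s. We derive its second term in the thermodynamic limit. In dimension three, the ground state energy per electron at density $\rho\to0$ is $e_J\rho^{1/3}+\zeta\rho^{1/2}+o(\rho^{1/2})$, and no crystallization hypothesis is needed. In dimension two it is $e_\triangle\rho^{1/2}+\zeta_\triangle\rho^{3/4}+o(\rho^{3/4})$, where both constants are those of the triangular lattice. We also show that quantum ground states select the classical ground states of least zero-point energy.

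The proof carries the Sandier–Serfaty method of probability measures on blow-up profiles one order further, from the energy to the spectrum of its Hessian.

**Keywords:** jellium, electron gas, Wigner crystal, zero-point energy, thermodynamic limit, triangular lattice.

## 1 Introduction

This paper concerns the second term in the low-density expansion of the energy of the electron gas. The classical quantity which gives this term is defined in Section 1.1, and its properties are stated in Section 1.2. Sections 1.3–1.6 present the quantum model, earlier work and the main results. Section 1.7 describes the method.

Throughout, $d\in\{2,3\}$ and $g(x)=1/|x|$. The letter $C$ denotes universal constants, and $\lambda_\pm=\max(\pm\lambda,0)$.

### 1.1 The zero-point energy $Z$

Let $\Omega=\Omega_N\subset\mathbb R^d$ be the open ball of volume $N$ centered at $0$, and let $b=g*\mathbf 1_\Omega$. The classical jellium energy of $X=(x_1,\dots,x_N)$ is
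$$V_N(X)=\sum_{i<j}g(x_i-x_j)-\sum_i b(x_i)+\frac12\int_\Omega b .$$
We set
$$v_N=\min_{\overline\Omega^N}V_N,\qquad e_J=\liminf_{N\to\infty}\frac{v_N}{N}.$$
The lower limit is a finite limit, by [LN] if $d=3$ and by Theorem 2 below if $d=2$. The potential felt by particle $i$ is
$$\varphi_i(x)=\sum_{j\ne i}g(x-x_j)-b(x).$$

**Definition 1.1.** A configuration $X\in\overline\Omega^N$ is *stable* if $\varphi_i(x_i)\le \inf_{\mathbb R^d}\varphi_i+1$ for every $i$.

Let $c_2=0$ and $c_3=4\pi/3$. We associate to $X$ the symmetric matrix $H(X)$ with $d\times d$ blocks
$$H_{ii}=c_d\,\mathrm{Id}+\sum_{j\neq i}D^2g(x_i-x_j),\qquad H_{ij}=-D^2g(x_i-x_j)\quad(i\ne j). \tag{1.1}$$
Away from $\partial\Omega$ this is the Hessian of $V_N$, up to a vanishing error if $d=2$. We write
$$Z_N(X)=\frac1{2N}\operatorname{Tr}\sqrt{H(X)_+}.$$
Section 2 provides universal constants $r_0\in(0,\frac12]$ and $C_0$ such that stable configurations satisfy $|x_i-x_j|\ge r_0$ and $|H_{ii}|\le C_0$.

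**Definition 1.2.** A *profile* is a pair $\omega=(\Lambda,D)$. Here $\Lambda\subset\mathbb R^d$ has mutual distances at least $r_0$, and each $x\in\Lambda$ is marked with a symmetric matrix $D_x$ with $|D_x|\le C_0$. The *phonon operator* of $\omega$ acts on $\ell^2(\Lambda;\mathbb R^d)$ by
$$(H_\omega u)_x=D_xu_x-\sum_{y\ne x}D^2g(x-y)\,u_y .$$

The space $\mathcal X$ of profiles is compact and metrizable for the vague convergence of $\sum_x\delta_{(x,D_x)}$. The translations $\theta_y:\Lambda\mapsto\Lambda-y$ act continuously on it. A stable $X$ defines a profile $\omega_X$, with marks $H_{ii}$, and a probability measure on $\mathcal X$,
$$P_X=\frac1{|\Omega|}\int_\Omega\delta_{\theta_y\omega_X}\,dy. \tag{1.2}$$
Fix a continuous $\chi\ge0$, supported in $B(0,1)$, with $\int\chi=1$.

**Definition 1.3.** The set $\mathcal G$ of *classical ground states* consists of all weak limits of $P_{X_n}$, where $X_n$ is a stable configuration of $N_n\to\infty$ particles and $V_{N_n}(X_n)/N_n\to e_J$. The *zero-point energy* of $P\in\mathcal G$ is
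$$Z(P)=\frac12\int\sum_{x\in\Lambda}\chi(x)\operatorname{tr}\Big(\sqrt{(H_\omega)_+}\Big)_{xx}\,dP(\omega),$$
and $\zeta=\inf_{\mathcal G}Z$.

Some comments are in order.

1. The measures in $\mathcal G$ are translation-invariant, so $Z(P)$ does not depend on $\chi$.
2. Stability is no real restriction. Any configuration of energy $v_N+o(N)$ becomes stable after $o(N)$ points are relocated (Lemma 2.1).
3. For $d=2$ the marks are absolutely convergent sums over $\Lambda$. For $d=3$ these sums are not absolutely convergent, so we record them in the profile.
4. If $P$ is carried by copies of a Bravais lattice with constant marks, then $H_\omega$ is a convolution operator. In that case $Z(P)$ is the usual average over the Brillouin zone of half the sum of the phonon frequencies.

### 1.2 Results on the zero-point energy

**Theorem 1.**

1. *$\mathcal G$ is a nonempty compact set of translation-invariant measures of intensity $1$. The function $Z$ is continuous on $\mathcal G$, so $\zeta$ is achieved.*
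2. *If $P\in\mathcal G$, then $H_\omega\ge0$ for $P$-almost every $\omega$.*
3. *If $d=3$ and $P\in\mathcal G$, then also $H_\omega\le4\pi$ almost surely, and*
$$\sqrt\pi\le Z(P)<\sqrt{3\pi}.$$

The number $\sqrt{4\pi}$ is the plasma frequency. Item 3 says that no phonon of any classical ground state, periodic or not, exceeds it.

For $d=2$, let $\triangle$ be the triangular lattice of density $1$ and let $p_\tau(x)=(4\pi\tau)^{-1}e^{-|x|^2/4\tau}$. Define
$$e_\triangle=\sqrt\pi\int_0^\infty\Big(\sum_{x\in\triangle\setminus0}p_\tau(x)-1\Big)\frac{d\tau}{\sqrt\tau},\qquad 
\mathsf D(k)=\sum_{x\in\triangle\setminus0}(1-\cos k\cdot x)\,D^2g(x),$$
and, with $\mathrm{BZ}$ the Brillouin zone of $\triangle$,
$$\zeta_\triangle=\frac1{2|\mathrm{BZ}|}\int_{\mathrm{BZ}}\operatorname{tr}\sqrt{\mathsf D(k)}\,dk .$$

**Theorem 2.** *Let $d=2$. Then $v_N/N\to e_\triangle$. Every $P\in\mathcal G$ is carried by isometric copies of $\triangle$, and $Z(P)=\zeta_\triangle$.*

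The proof rests on the universal optimality of $\triangle$, conjectured by Cohn and Kumar [CK] and proved in the recent preprint [O1]. It is recalled in Section 4. None of our three-dimensional statements uses it.

### 1.3 The electron gas

For $h>0$ consider
$$\mathcal E_h(\Psi)=\int_{\Omega^N}\frac{h^2}2|\nabla\Psi|^2+V_N|\Psi|^2 .$$
Let $E_N(h)$ be the minimum of $\mathcal E_h$ over normalized antisymmetric $\Psi\in H^1_0(\Omega^N)$, with a fixed number of spin states. Everything below holds for bosons as well. We set
$$e^-(h)=\liminf_{N\to\infty}\frac{E_N(h)}N,\qquad e^+(h)=\limsup_{N\to\infty}\frac{E_N(h)}N .$$
For $d=3$, Lieb and Narnhofer [LN] proved that the thermodynamic limit exists, that is, $e^-=e^+$.

By scaling, the energy per electron of the gas at density $\rho$, in Hartree units, is $\rho^{1/d}e^\pm(h)$ with $h=\rho^{1/(2d)}$. Low density is thus a semiclassical limit, taken *after* the number of particles has gone to infinity.

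### 1.4 Physical behaviour: Wigner's expansion

Wigner [W1, W2] argued that a dilute electron gas forms a lattice. Its energy should then be the electrostatic energy of the lattice, plus the zero-point energy of the vibrations. In Rydberg units, with $r_s$ the radius of the ball of volume $1/\rho$, the predictions are
$$-\frac{1.79}{r_s}+\frac{2.65}{r_s^{3/2}}+\cdots\quad(d=3),\qquad\qquad-\frac{2.21}{r_s}+\frac{1.63}{r_s^{3/2}}+\cdots\quad(d=2).$$
The first is computed for the body-centered cubic (bcc) lattice [CM, Ca], and the second for the triangular lattice [BM]. Wigner's own estimate of the second coefficient for $d=3$, obtained by letting the electrons oscillate independently, was $3$. All these computations assume the lattice and the harmonic approximation.

### 1.5 Connection to earlier mathematical works

The classical constant $e_J$ has been studied extensively; see the survey [Le]. Sandier and Serfaty [SS] described the planar logarithmic problem by a renormalized energy, averaged against translation-invariant measures on blow-up profiles. This was extended to other dimensions and kernels in [RS, PS1]. The equality of the different definitions of $e_J$ is proved in [CP, LLS2].

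In 2026 the planar classical problem was solved. The Gaussian and Riesz cases are in [O1], and the logarithmic case is in [O1, O2]. Uniqueness and rigidity are addressed in [FP, MS]. In dimension three the classical problem is open.

For the quantum gas, the first two terms at *high* density are due to Graf and Solovej [GS]. At low density, Lewin, Lieb and Seiringer [LLS1] established convergence to the classical energy for the closely related uniform electron gas. This corresponds to the first term of Wigner's expansion. To our knowledge, neither the value nor the existence of the second term has been proved for $d=2$ or $d=3$.

The harmonic approximation is classical for finitely many particles [Si]. A density-constrained version is studied in [CDS]. Helffer and Sjöstrand [HS, Sj] made the approximation uniform in the number of variables for potentials with a single nondegenerate well. Jellium is far from that setting. It has many wells, its phonons have no gap, its interaction is singular and of long range, and for $d=3$ its minimizers are unknown.

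### 1.6 Main results on the electron gas

**Theorem 3.** *Let $d\in\{2,3\}$. As $h\to0$,*
$$e^\pm(h)=e_J+\zeta h+o(h).$$
*Thus the energy per electron as $\rho\to0$ is*
$$e_J\,\rho^{1/3}+\zeta\,\rho^{1/2}+o(\rho^{1/2})\quad\text{if }d=3,\qquad e_\triangle\,\rho^{1/2}+\zeta_\triangle\,\rho^{3/4}+o(\rho^{3/4})\quad\text{if }d=2 .$$

For $d=2$ these are exactly the two terms computed in [BM]. For $d=3$, the coefficient of $r_s^{-3/2}$ in Rydberg units exists and lies in $[\sqrt3,3)$. We do not prove that the bcc lattice is optimal. If it is the only classical ground state, with the marks $\frac{4\pi}3\mathrm{Id}$ dictated by cubic symmetry, then $\zeta$ is the phonon sum of [CM, Ca].

The proof also describes the quantum ground states. For an arbitrary $X$, let $\bar P_X$ be defined as in (1.2), but without marks. It is a probability measure on the space of locally finite counting measures. We metrize the vague topology on this space, and write $\operatorname{dist}$ for the associated Lévy–Prokhorov distance. Let $\bar{\mathcal G}_{\min}$ be the set of minimizers of $Z$ over $\mathcal G$, with the marks forgotten.

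**Theorem 4.** *Let $\Psi_{N,h}$ be a minimizer for $E_N(h)$. For every $\eta>0$,*
$$\lim_{h\to0}\limsup_{N\to\infty}\int_{\{\operatorname{dist}(\bar P_X,\bar{\mathcal G}_{\min})>\eta\}}|\Psi_{N,h}|^2=0 .$$
*Moreover, the kinetic energy accounts for half of the second term:*
$$\lim_{h\to0}\limsup_{N\to\infty}\Big|\frac1{hN}\int\frac{h^2}2|\nabla\Psi_{N,h}|^2-\frac\zeta2\Big|=0 .$$

So if the classical problem is degenerate, quantum fluctuations select the ground states of least zero-point energy. This is a statement about local order only.

### 1.7 Use of blow-up profiles

The idea taken from [SS] is to look at a large configuration from all possible centers at once, as in (1.2). An energy per unit volume then becomes the integral of a local function against a measure which is translation-invariant in the limit. One can identify a next-order term in this way without knowing the minimizers.

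We apply this idea to the spectrum of the Hessian. The quantity $\operatorname{Tr}\sqrt{H_+}$ is not a sum of local terms, but it is still the average of a continuous function of the profile (Lemma 3.1). Compactness in the space of profiles makes the upper and lower bounds meet. For $d=2$, the ergodic theorem lets us apply [O1] to almost every profile.

The remaining difficulty is to justify the harmonic approximation uniformly in $N$. We confine every particle to a small cube, at a cost $o(h)$ per particle. We then show that freezing a small fraction of the particles leaves a potential which is almost convex in all the others (Propositions 2.4 and 5.1). No spectral gap is needed.

### 1.8 Plan of the paper

Part I is purely classical. Section 2 studies stable configurations, and Sections 3 and 4 prove Theorems 1 and 2. Part II deals with the quantum problem. Section 5 proves the lower bound and deduces Theorems 3 and 4 from it and from the upper bound, which is established in Section 6.

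# Part I. The zero-point energy

## 2 Stable configurations

### 2.1 Relocation and separation

The separation argument below goes back to an unpublished idea of Lieb; see [PS1, Le].

**Lemma 2.1.**

1. *We have $V_N\ge v_N$ on all of $(\mathbb R^d)^N$, and minimizers over $\overline\Omega^N$ are stable.*
2. *If $X\in\overline\Omega^N$ has finite energy, there is a stable $\tilde X$ with $V_N(\tilde X)\le V_N(X)$ which differs from $X$ in at most $V_N(X)-v_N$ indices.*
3. *The points of a stable configuration are at mutual distance at least $r_0$, for a universal $r_0\in(0,\frac12]$.*

*Proof.* For $d=3$, let $\varpi$ be the uniform probability measure on the unit sphere. For $d=2$, let $\varpi$ be the probability measure with density $\pi^{-2}|y|^{-2}(|y|^2-1)^{-1/2}$ on $\{|y|>1\}$. By the formulas of Newton and M. Riesz [La], the function $\Gamma=g-g*\varpi$ vanishes for $|x|\ge1$. For $|x|<1$ it equals
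$$\frac1{|x|}-1\quad(d=3),\qquad\frac{2\arccos|x|}{\pi|x|}\quad(d=2).$$
In particular $\Gamma\ge0$, $\Gamma\in L^1$, and $\Gamma(x)\to+\infty$ as $x\to0$. Let $\varpi_r$ be the dilate of $\varpi$ by $r$, and let $\Gamma_r=r^{-1}\Gamma(\cdot/r)$. Then
$$\varphi_i-\varphi_i*\varpi_r=\sum_{j\ne i}\Gamma_r(\cdot-x_j)-\Gamma_r*\mathbf 1_\Omega. \tag{2.1}$$

The function $\varphi_i$ is lower semicontinuous and is equivalent to $-1/|x|$ at infinity. Its minimum is therefore attained, on a compact set. Let $x$ be a minimum point farthest from $0$. If $x\notin\overline\Omega$, then (2.1) with small $r$ gives $\varphi_i(x)\ge\varphi_i*\varpi_r(x)$. This is impossible, because $\varpi_r(\cdot-x)$ charges points farther from $0$ than $x$. Hence $\inf\varphi_i$ is attained in $\overline\Omega$.

Moving $x_i$ to a minimum point of $\varphi_i$ lowers $V_N$ by $\varphi_i(x_i)-\inf\varphi_i$. This gives item 1. For item 2, make such a move as long as some particle violates Definition 1.1. Each move gains more than $1$, so there are at most $V_N(X)-v_N$ moves.

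Finally, if $X$ is stable and $j\neq i$, then (2.1) with $r=1$ gives
$$1\ge\varphi_i(x_i)-\inf\varphi_i\ge\Gamma(x_i-x_j)-\|\Gamma\|_{L^1},$$
which proves item 3. ∎

### 2.2 Bounds on the Hessian

We call a set *separated* if its mutual distances are at least $r_0$. Let $\sigma$ be the indicator function of $B(0,r_0/3)$, normalized to have integral $1$. For a stable $X$, put
$$\mathcal U(X)=\{Y:\ |y_i-x_i|\le r_0/4\ \text{ for all }i\},\qquad \mathcal B=\{i:\operatorname{dist}(x_i,\partial\Omega)\ge\log N\}.$$
We call $\mathcal B$ the set of bulk indices. By separation,
$$|\mathcal B^c|\le CN^{1-1/d}\log N. \tag{2.2}$$
For a set of indices $S$, we write $H_S$ for the corresponding principal submatrix of $H$, and $D^2_SV_N$ for the Hessian in the variables $(x_i)_{i\in S}$.

**Lemma 2.2.** *There are universal constants $C_0$ and $C_*$ with the following properties.*

1. *If $X$ is stable, then $|H(X)_{ii}|\le C_0$.*
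2. *For every profile $\omega$, $\|H_\omega\|\le C_*$.*
3. *If $X$ is stable and $Y\in\mathcal U(X)$, then*
$$\|D^2_{\mathcal B}V_N(Y)-H(X)_{\mathcal B}\|\le C\max_i|y_i-x_i|+\frac C{\log N}.$$
4. *If $X$ is stable and $Y,Y'\in\mathcal U(X)$ differ in a single index, then $|V_N(Y)-V_N(Y')|\le C\log N$.*

*Proof.* We have $|D^kg(x)|\le C|x|^{-1-k}$ for $k\le3$. Over a separated set, $\sum_{y\ne x}|x-y|^{-p}$ is bounded if $p>d$. For $p=d$ it is at most $C\log N$ when the set has $N$ points.

The background potential has the following properties. If $d=3$, then $|D^2b|\le C$ almost everywhere and $-D^2b=c_3\mathrm{Id}$ in $\Omega$. If $d=2$ and $x\in\Omega$, then $D^2b(x)=-\int_{\Omega^c}D^2g(x-y)\,dy$. In both cases,
$$|D^2b(x)+c_d\,\mathrm{Id}|\le\frac{C}{\operatorname{dist}(x,\partial\Omega)}\qquad(x\in\Omega). \tag{2.3}$$

*Item 1.* For $d=2$ the sum in (1.1) converges absolutely, with a uniform bound. Let $d=3$ and $\psi_i=\varphi_i+b$. Then $|D^3\psi_i|\le C$ on $B(x_i,r_0/4)$. For $|y|\le r_0/4$, stability gives
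$$\varphi_i(x_i+y)+\varphi_i(x_i-y)-2\varphi_i(x_i)\ge-2 .$$
By Taylor's formula and the bound on $D^2b$, it follows that $D^2\psi_i(x_i)\ge-C$. This matrix has trace zero, so it is bounded. We note for later use that $|\nabla\varphi_i(x_i)|\le C$, as follows now from $\varphi_i(x_i+y)\ge\varphi_i(x_i)-1$.

*Item 2.* For $d=2$, apply Schur's test. For $d=3$, Newton's theorem shows that $-D^2g(x-y)=-D^2(g*\sigma*\sigma)(x-y)$ for distinct $x,y\in\Lambda$. Let $u$ be finitely supported and $U=\sum_xu_x\sigma(\cdot-x)$. The quadratic form of the kernel $-D^2(g*\sigma*\sigma)$, diagonal included, equals
$$\int_{\mathbb R^3}\frac{4\pi|k\cdot\widehat U(k)|^2}{|k|^2}\frac{dk}{(2\pi)^3}.$$
This lies between $0$ and $4\pi\|U\|_{L^2}^2=C|u|^2$. The diagonal blocks of this kernel and of $H_\omega$ are bounded, so item 2 follows.

*Item 3.* We have
$$|D^2g(y_i-y_j)-D^2g(x_i-x_j)|\le C\max_l|y_l-x_l|\;|x_i-x_j|^{-4}.$$
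Conclude by Schur's test and (2.3).

*Item 4.* Let $i$ be the index in question. If $d=3$, the force on particle $i$ at any point of $\mathcal U(X)$ differs from its value at $X$ by at most $C+C\sum_{j\neq i}|x_i-x_j|^{-3}\le C\log N$. At $X$ it is bounded, by the proof of item 1. If $d=2$, the force due to the other particles is at most $C\sum_{j\ne i}|x_i-x_j|^{-2}\le C\log N$. Moreover $|b(y)-b(y')|\le C\log N$ when $|y-y'|\le1$. ∎

The next statement is an immediate consequence of Cauchy's interlacing theorem.

**Lemma 2.3.** *Let $A'$ be obtained from a symmetric matrix $A$ by deleting $k$ rows and the corresponding columns. If $f\ge0$ is nondecreasing, then*
$$0\le\operatorname{Tr}f(A)-\operatorname{Tr}f(A')\le k\,f(\|A\|).$$

### 2.3 Almost minimizers are almost convex

**Proposition 2.4.** *Let $\varepsilon>0$ be small and $N\ge N_0(\varepsilon)$. Let $X$ be stable with $V_N(X)\le v_N+\varepsilon N$. Then there is $S\subset\mathcal B$ such that*
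$$|S^c|\le2\varepsilon^{1/4}N\qquad\text{and}\qquad H(X)_S\ge-C\varepsilon^{1/4}.$$

*Proof.* Set $\kappa=\varepsilon^{1/4}\le r_0/4$. Let $Y$ minimize
$$V_N(Y)+\kappa\sum_i|y_i-x_i|^2$$
under the constraints $|y_i-x_i|\le\kappa$ for $i\in\mathcal B$ and $y_i=x_i$ for $i\notin\mathcal B$. Comparison with $X$ gives
$$\kappa\sum_i|y_i-x_i|^2\le V_N(X)-V_N(Y)\le\varepsilon N .$$
Hence $|y_i-x_i|=\kappa$ for at most $\varepsilon\kappa^{-3}N=\kappa N$ indices. Let $S$ be the set of the remaining bulk indices. By (2.2), $|S^c|\le2\kappa N$ for large $N$.

No constraint is active on $S$, so the second-order optimality condition gives $D^2_SV_N(Y)+2\kappa\ge0$. Lemma 2.2(3) concludes the proof. ∎

## 3 Proof of Theorem 1

For a continuous $f:\mathbb R\to\mathbb R$, define
$$z_f(\omega)=\sum_{x\in\Lambda}\chi(x)\operatorname{tr}f(H_\omega)_{xx}.$$

**Lemma 3.1.** *The function $z_f$ is continuous on $\mathcal X$. For every stable $X$,*
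$$\Big|\int z_f\,dP_X-\frac1N\operatorname{Tr}f(H(X))\Big|\le CN^{-1/d}\sup_{[-C_*,C_*]}|f|. \tag{3.1}$$

*Proof.* Let $\hat\sigma=\sigma/\|\sigma\|_{L^2}$. The map $\iota_\omega u=\sum_xu_x\hat\sigma(\cdot-x)$ embeds $\ell^2(\Lambda;\mathbb R^d)$ isometrically in $L^2(\mathbb R^d;\mathbb R^d)$. The operators $T_\omega=\iota_\omega H_\omega\iota_\omega^*$ are self-adjoint and uniformly bounded.

Suppose that $\omega_n\to\omega$, and let $F\in L^2$ have compact support. Then $T_{\omega_n}F\to T_\omega F$ in $L^2_{\rm loc}$, because on a bounded set only finitely many converging points and marks are involved. Outside a large ball $B(0,R)$, the squared norm of $T_{\omega_n}F$ is at most $C_FR^{d-6}$, uniformly in $n$. Thus $T_{\omega_n}\to T_\omega$ strongly, and so $f(T_{\omega_n})\to f(T_\omega)$ strongly. Continuity of $z_f$ now follows from
$$\operatorname{tr}f(H_\omega)_{xx}=\sum_{a=1}^d\big\langle\hat\sigma(\cdot-x)e_a,\ f(T_\omega)\,\hat\sigma(\cdot-x)e_a\big\rangle .$$

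By Fubini's theorem,
$$\int z_f\,dP_X=\frac1N\sum_i\Big(\int_\Omega\chi(x_i-y)\,dy\Big)\operatorname{tr}f(H(X))_{ii}.$$
The weight in parentheses lies in $[0,1]$. It equals $1$ except for at most $CN^{1-1/d}$ indices. This proves (3.1). ∎

*Item 1.* Minimizers of $V_N$ are stable and $\mathcal X$ is compact, so $\mathcal G\neq\varnothing$. A diagonal argument shows that $\mathcal G$ is closed, hence compact. Its elements are translation-invariant because $|\Omega\,\Delta\,(\Omega+y)|=o(N)$ for each $y$. They have intensity $1$ by (3.1) with $f=1$. Finally $Z(P)=\int z_f\,dP$ with $f(\lambda)=\frac12\sqrt{\lambda_+}$, so $Z$ is continuous.

We record a consequence of (3.1):
$$\text{if the }X_n\text{ are as in Definition 1.3 and }P_{X_n}\to P,\text{ then }Z_{N_n}(X_n)\to Z(P). \tag{3.2}$$

*Item 2.* Let $P_{X_n}\to P$ as in Definition 1.3. Apply Proposition 2.4, and then Lemma 2.3 to $-H(X_n)$. For every small $\varepsilon$ and all large $n$, we get
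$$\operatorname{Tr}H(X_n)_-\le C\varepsilon^{1/4}N_n .$$
Hence $\int z_f\,dP=0$ for $f(\lambda)=\lambda_-$. By translation invariance, almost surely all the diagonal blocks of the nonnegative operator $(H_\omega)_-$ vanish. Therefore $(H_\omega)_-=0$.

*Item 3.* Let $d=3$. The blocks of $H_\omega$ are symmetric matrices. The off-diagonal ones have trace $0$, and almost surely the diagonal ones have trace $4\pi$.

Let $L_av=e_a\times v$ for $a=1,2,3$. Every $3\times3$ matrix $M$ satisfies
$$\sum_aL_a^TML_a=(\operatorname{tr}M)\,\mathrm{Id}-M^T .$$
(This identity underlies the reduction criterion of quantum information theory [HH].) Let $L_a$ act at every site of $\Lambda$. Applying the identity block by block and using item 2, we obtain
$$4\pi-H_\omega=\sum_aL_a^TH_\omega L_a\ge0 .$$

The formula $\int f\,d\nu=\int z_f\,dP$ therefore defines a positive measure $\nu$ on $[0,4\pi]$. It has mass $3$ and first moment $4\pi$, and $Z(P)=\frac12\int\sqrt\lambda\,d\nu$. The inequality $\sqrt\lambda\ge\lambda/\sqrt{4\pi}$ on $[0,4\pi]$ gives $Z(P)\ge\sqrt\pi$.

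Jensen's inequality gives $Z(P)\le\frac32\sqrt{4\pi/3}=\sqrt{3\pi}$, with equality only if $\nu$ is a multiple of a Dirac mass. In that case $H_\omega$ would almost surely be a multiple of the identity. This is impossible, because its off-diagonal blocks do not vanish and $\Lambda$ is infinite with positive probability. ∎

## 4 The planar case: proof of Theorem 2

In this section $d=2$. We use the following result, for Gaussians only.

**Theorem A** ([O1]). *Let $\Lambda\subset\mathbb R^2$ be locally finite, let $\Lambda_R=\Lambda\cap B(0,R)$, and assume that $\#\Lambda_R/(\pi R^2)\to1$. For every nonnegative completely monotone function $f$,*
$$\liminf_{R\to\infty}\frac1{\#\Lambda_R}\sum_{x\ne y\in\Lambda_R}f(|x-y|^2)\ge\sum_{x\in\triangle\setminus0}f(|x|^2).$$

We pass from Gaussians to the Coulomb kernel by a heat kernel representation, as in [PS2]. We have
$$g=\int_0^\infty p_\tau\,w(\tau)\,d\tau,\qquad w(\tau)=2\sqrt{\pi/\tau}.$$
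Hence $V_N=\int_0^\infty V_N^\tau\,w(\tau)\,d\tau$, where $V_N^\tau$ is defined like $V_N$ with $p_\tau$ in place of $g$. Writing $\mu=\sum_i\delta_{x_i}$, we have
$$V_N^\tau=\frac12\big\|p_{\tau/2}*(\mu-\mathbf 1_\Omega)\big\|_{L^2}^2-\frac N2p_\tau(0). \tag{4.1}$$
Also $V_N^\tau\ge-N$, since $p_\tau*\mathbf 1_\Omega\le1$. Therefore
$$\frac{V_N^\tau}N\ge-\min\Big(1,\frac1{8\pi\tau}\Big), \tag{4.2}$$
and the right-hand side is integrable against $w$. In particular $e_J>-\infty$. Set $G_\tau^\triangle=\sum_{x\in\triangle\setminus0}p_\tau(x)$.

**Step 1: $\limsup v_N/N\le e_\triangle$.** Let $X$ consist of $N$ points of $\triangle$ closest to $0$. Let $\Omega'$ be the union of their Voronoi cells, and let $V'$ be the energy of $X$ with background $\Omega'$. The function $q=\mathbf 1_{\Omega'}-\mathbf 1_\Omega$ is supported within distance $C$ of $\partial\Omega$, and
$$V_N(X)-V'=\int q\;g*(\mu-\mathbf 1_{\Omega'})+\frac12\int q\;g*q .$$
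Each cell, together with its point, is neutral and has no dipole moment. Its potential is thus bounded by $C\min(|x|^{-1},|x|^{-3})$, where $x$ is the position relative to that point. The first integral is therefore $O(\sqrt N)$. The second is $O(\sqrt N\log N)$.

For fixed $\tau$ we have $V'^\tau/N\to\frac12(G^\triangle_\tau-1)$. For $\tau\le1$ we have $|V'^\tau|\le CN$. For $\tau\ge1$, neutrality of the cells gives
$$|p_{\tau/2}*(\mu-\mathbf 1_{\Omega'})|\le C\tau^{-1/2}\,p_\tau*\mu .$$
The function $p_\tau*\mu$ is bounded by $C$ and has integral $N$, so the analogue of (4.1) yields $|V'^\tau|\le CN/\tau$. By dominated convergence, $V'/N\to e_\triangle$. Lemma 2.1(1) gives $v_N\le V_N(X)$, which proves the claim.

**Step 2: the density of a ground state is $1$ almost surely.** Let $P\in\mathcal G$, with $X_n$ as in Definition 1.3. Define
$$F_\tau(\omega)=\sum_{x\in\Lambda}\chi(x)\sum_{y\in\Lambda\setminus x}p_\tau(x-y),\qquad G_\tau(P)=\int F_\tau\,dP .$$
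The function $F_\tau$ is continuous on $\mathcal X$. As in the proof of (3.1), $V^\tau_{N_n}(X_n)/N_n\to\frac12(G_\tau(P)-1)$. By (4.2) and Fatou's lemma,
$$e_\triangle\ge e_J\ge\frac12\int_0^\infty\big(G_\tau(P)-1\big)\,w(\tau)\,d\tau. \tag{4.3}$$

By the multiparameter ergodic theorem, almost every $\Lambda$ has a density $\varrho(\omega)$ along centered balls. This density is the conditional expectation of $\sum_{x\in\Lambda}p_{\tau/2}(x)$ with respect to the invariant $\sigma$-algebra $\mathcal I$. Translation invariance and the semigroup property give
$$G_\tau(P)-1+p_\tau(0)=\operatorname{Var}\Big(\sum_{x\in\Lambda}p_{\tau/2}(x)\Big)\ge\operatorname{Var}(\varrho).$$
Now $p_\tau(0)w(\tau)$ is integrable at infinity and $w$ is not. So (4.3) forces $\operatorname{Var}(\varrho)=0$, that is, $\varrho=1$ almost surely.

**Step 3: equality for all Gaussians.** By the ergodic theorem and separation, almost surely
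$$\frac1{\#\Lambda_R}\sum_{x\ne y\in\Lambda_R}p_\tau(x-y)\longrightarrow\mathbb E[F_\tau\mid\mathcal I].$$
Theorem A then gives $G_\tau(P)\ge G_\tau^\triangle$. Inserting this in (4.3), we find $e_J=e_\triangle$. Together with Step 1, this proves that $v_N/N\to e_\triangle$. We also find $G_\tau(P)=G^\triangle_\tau$ for almost every $\tau$, hence for every $\tau$ by continuity.

**Step 4: conclusion.** By uniqueness for the Laplace transform, the mean number of neighbors per point at any given range of distances is the same for $P$ as for $\triangle$. Let $a$ be the minimal distance in $\triangle$. Then almost surely no two points of $\Lambda$ are closer than $a$, and the mean number of neighbors at distance exactly $a$ is $6$.

A point cannot have more than six such neighbors. So every point has exactly six, and they form a regular hexagon. Starting from one point, we see that $\Lambda$ contains an isometric copy of $\triangle$. There is no room for any other point.

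The relation $D_x=\sum_{y\ne x}D^2g(x-y)$ holds for $\omega_X$, and it is preserved under limits because the sum converges uniformly. Up to a rotation, $H_\omega$ is thus the convolution operator on $\triangle$ with symbol $\mathsf D(k)$. By Theorem 1(2), $\mathsf D(k)\ge0$, and therefore $Z(P)=\zeta_\triangle$. ∎

# Part II. From the electron gas to the zero-point energy

## 5 Lower bound

Let $K=1+\frac d2\sqrt{C_*}$. Then $Z_N\le K-1$ on stable configurations, and $\zeta\le K-1$.

### 5.1 The harmonic approximation in a small cube

**Proposition 5.1.** *Let $h$ be small, $N\ge N_0(h)$ and $\delta=h^{7/16}$. Let $\mathcal C$ be the intersection of $\overline\Omega^N$ with a cube of $\mathbb R^{dN}$ of side $2\delta$, parallel to the axes. Then one of the following holds.*

(a) *$V_N>v_N+KhN$ on $\mathcal C$.*

(b) *There are $X^0\in\mathcal C$ and a stable $\tilde X$, differing from $X^0$ in at most $KhN$ indices, with the following properties. We have $V_N(\tilde X)\le v_N+KhN$, and every $\psi\in H^1_0(\Omega^N)$ supported in $\mathcal C$ satisfies*
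$$\mathcal E_h(\psi)\ge\Big(v_N+hN\,Z_N(\tilde X)-Ch^{9/8}N\Big)\|\psi\|_{L^2}^2 .$$

No symmetry of $\psi$ is assumed.

*Proof.* Suppose that (a) fails, and choose $X^0\in\mathcal C$ with $V_N(X^0)\le v_N+KhN$. Let $\tilde X$ be given by Lemma 2.1(2). It differs from $X^0$ on a set of indices $M$ with $|M|\le KhN$. Put $\eta=h^{1/4}$.

**Step 1: most particles do not feel the relocations.** Define
$$w_i=\sum_{j\in M}\Big(|\tilde x_i-x^0_j|^{-d-1}+|\tilde x_i-\tilde x_j|^{-d-1}\Big),$$
so that $w_i=+\infty$ for $i\in M$. Since $\tilde X$ is separated, $\sum_i\min(w_i,1)\le C|M|$. Hence $w_i\le\eta$ for all but $C|M|/\eta$ indices.

If $w_i\le\eta$, then $\tilde x_i$ is at distance at least $1$ from all the points $x_j^0$ and $\tilde x_j$ with $j\in M$. For such $i$ we set
$$t_i=\sum_{j\in M}\Big(D^2g(\tilde x_i-x^0_j)-D^2g(\tilde x_i-\tilde x_j)\Big).$$
We claim that $|t_i|\le C\eta$, except for at most $C|M|/\eta$ further indices.

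For $d=2$ this is clear, since $|t_i|\le Cw_i$. For $d=3$, let
$$F=\sum_{j\in M}\big(\sigma(\cdot-x_j^0)-\sigma(\cdot-\tilde x_j)\big).$$
By Newton's theorem, $|D^2(g*F)-t_i|\le Cw_i\le C\eta$ on $B(\tilde x_i,r_0/3)$. These balls are disjoint. The weak $(1,1)$ inequality of Calderón and Zygmund [St] gives
$$\big|\{|D^2(g*F)|>\eta\}\big|\le\frac{C\|F\|_{L^1}}\eta\le\frac{C|M|}\eta,$$
and the claim follows.

**Step 2: choice of the active particles.** Let $S$ be given by Proposition 2.4, applied to $\tilde X$ with $\varepsilon=Kh$. Let $I$ be the set of $i\in S$ such that $w_i\le\eta$ and $|t_i|\le C\eta$, and let $A=H(\tilde X)_I$. Then
$$|I^c|\le C\eta N,\qquad A\ge-C_1\eta, \tag{5.1}$$
where $C_1$ is universal. We claim that, for a universal $C_2$,
$$\|D_I^2V_N(Y)-A\|\le C_2\eta\qquad\text{for all }Y\in\mathcal C. \tag{5.2}$$

Indeed, $|y_j-x_j^0|\le C\delta$ for every $j$, and $x_j^0=\tilde x_j$ for $j\notin M$. For $i\in I$ and $j\notin M$, $j\ne i$, we thus have
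$$|D^2g(y_i-y_j)-D^2g(\tilde x_i-\tilde x_j)|\le C\delta\,|\tilde x_i-\tilde x_j|^{-4}.$$
By Schur's test, these terms contribute at most $C\delta$ to the norm in (5.2). The particles of $M$ affect only the diagonal blocks, and their contribution is
$$\sum_{j\in M}\Big(D^2g(y_i-y_j)-D^2g(\tilde x_i-\tilde x_j)\Big)=t_i+O(\delta w_i)=O(\eta).$$
The background contributes at most $C/\log N$, by (2.3). Since $\delta\le\eta$ and $N$ is large, (5.2) follows.

**Step 3: comparison with a harmonic oscillator.** Freeze the variables $(y_j)_{j\notin I}$ at distinct positions compatible with $\mathcal C$. Let $W$ denote $V_N$ as a function of $y=(y_i)_{i\in I}$. Since $I\subset\mathcal B$, the variable $y$ ranges over a full cube $Q$ of side $2\delta$. Let $c$ be its center, and set
$$\widetilde W(y)=W(y)+\tfrac12(C_1+C_2)\,\eta\,|y-c|^2 .$$
By (5.1) and (5.2), $D^2\widetilde W\ge A+C_1\eta\ge A_+$ on $Q$.

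Let $\bar y$ minimize $\widetilde W$ over $Q$. Then $\nabla\widetilde W(\bar y)\cdot(y-\bar y)\ge0$ for $y\in Q$, and $\widetilde W(\bar y)\ge v_N$. Taylor's formula gives
$$W(y)\ge v_N-C\eta\delta^2N+\tfrac12(y-\bar y)\cdot A_+(y-\bar y)\qquad(y\in Q).$$
On the whole space, and for any center $\bar y$,
$$-\frac{h^2}2\Delta+\frac12(y-\bar y)\cdot A_+(y-\bar y)\ \ge\ \frac h2\operatorname{Tr}\sqrt{A_+}.$$
We discard the kinetic energy of the frozen variables and integrate over them. This gives
$$\mathcal E_h(\psi)\ge\Big(v_N-C\eta\delta^2N+\frac h2\operatorname{Tr}\sqrt{A_+}\Big)\|\psi\|_{L^2}^2 .$$
By Lemma 2.3 and (5.1), $\frac12\operatorname{Tr}\sqrt{A_+}\ge NZ_N(\tilde X)-C\eta N$. Since $\eta\delta^2=h^{9/8}$ and $h\eta=h^{5/4}$, (b) holds. ∎

### 5.2 Proof of Theorem 3

**Lower bound.** Choose $\beta\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\beta(t-k)^2=1$. For $k\in\mathbb Z^{dN}$, let
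$$\beta_k(X)=\prod_{a=1}^{dN}\beta(X_a/\delta-k_a),$$
where the $X_a$ are the scalar coordinates of $X$. Then $\sum_k\beta_k^2=1$ and $\sum_k|\nabla\beta_k|^2\le CN/\delta^2$. For normalized $\Psi$, the IMS localization formula [Si] gives
$$\mathcal E_h(\Psi)\ge\sum_k\mathcal E_h(\beta_k\Psi)-\frac{Ch^2N}{\delta^2},\qquad\text{where }\frac{h^2}{\delta^2}=h^{9/8}.$$

Apply Proposition 5.1 to the cube supporting $\beta_k$. Set $a_k=K$ in case (a), and $a_k=Z_N(\tilde X_k)$ in case (b). The weights $\pi_k=\|\beta_k\Psi\|_{L^2}^2$ add up to $1$, and we obtain
$$\frac{\mathcal E_h(\Psi)}N\ge\frac{v_N}N+h\sum_k\pi_ka_k-Ch^{9/8}. \tag{5.3}$$

We claim that
$$\liminf_{h\to0}\ \liminf_{N\to\infty}\ \inf_ka_k\ge\zeta. \tag{5.4}$$
Otherwise, since $K>\zeta$, there would be $h_n\to0$, $N_n\to\infty$ and stable configurations $\tilde X_n$ such that
$$V_{N_n}(\tilde X_n)\le v_{N_n}+Kh_nN_n\qquad\text{and}\qquad\limsup_nZ_{N_n}(\tilde X_n)<\zeta .$$
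Since $v_N/N\to e_J$, any limit point $P$ of $P_{\tilde X_n}$ belongs to $\mathcal G$. By (3.2) it satisfies $Z(P)<\zeta$, which is absurd.

From (5.3) and (5.4) we conclude that $e^-(h)\ge e_J+\zeta h-o(h)$.

**Upper bound.** We use Proposition 6.1 below. If $d=3$, let $P$ minimize $Z$ over $\mathcal G$, and let $X_n$ be a corresponding sequence in Definition 1.3. Proposition 6.1 and (3.2) give $e^-(h)\le e_J+\zeta h+Ch^{6/5}$, and $e^+=e^-$ by [LN].

If $d=2$, apply Proposition 6.1 for every $N$ to a minimizer $X_N$ of $V_N$. By Theorem 2 and (3.2), $Z_N(X_N)\to\zeta_\triangle=\zeta$ along the whole sequence. In both dimensions, therefore,
$$e^+(h)\le e_J+\zeta h+Ch^{6/5}. \tag{5.5}$$
This completes the proof. ∎

### 5.3 Proof of Theorem 4

Here $o(1)$ refers to the limit $N\to\infty$ followed by $h\to0$. Take $\Psi=\Psi_{N,h}$ in (5.3). By (5.5), $\sum_k\pi_ka_k\le\zeta+o(1)$. By (5.4), $a_k\ge\zeta-o(1)$ uniformly in $k$. It follows that, outside a set of indices $k$ of total weight $o(1)$, we are in case (b) and $Z_N(\tilde X_k)\le\zeta+o(1)$.

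For these $k$, compactness and (3.2) show that $P_{\tilde X_k}$ is within $o(1)$ of the set of minimizers of $Z$. Any $X$ in the $k$-th cube is obtained from the separated configuration $\tilde X_k$ by relocating at most $KhN$ points and displacing the others by at most $C\delta$. For fixed $R$, the ball $B(y,R)$ meets the old or new position of a relocated point only for a fraction at most $CR^dh$ of the centers $y\in\Omega$. Hence
$$\operatorname{dist}(\bar P_X,\bar P_{\tilde X_k})=o(1)$$
uniformly. Since $|\Psi|^2=\sum_k|\beta_k\Psi|^2$, the first assertion follows.

For the second, let $T=\frac{h^2}2\int|\nabla\Psi|^2$. Using $\Psi$ as a trial state for the parameter $\lambda h$, we get
$$E_N(\lambda h)\le E_N(h)+(\lambda^2-1)T .$$
By Theorem 3,
$$\frac T{hN}\ge\frac{\zeta}{1+\lambda}-o(1)\quad\text{if }\lambda>1,\qquad\frac T{hN}\le\frac\zeta{1+\lambda}+o(1)\quad\text{if }0<\lambda<1 .$$
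Now let $\lambda\to1$. ∎

## 6 Upper bound

**Proposition 6.1.** *Let $h$ be small and $N\ge N_0(h)$. Every stable $X$ satisfies*
$$E_N(h)\le V_N(X)+hN\,Z_N(X)+Ch^{6/5}N .$$

*Proof.* Put $\delta=h^{2/5}$, $A=H(X)_{\mathcal B}$ and $n=d|\mathcal B|$. For $u\in[-\delta,\delta]^n$, let $X+u$ be the configuration in which the bulk particles are displaced by $u$. By Lemma 2.2(3) and Taylor's formula, for large $N$,
$$V_N(X+u)\le V_N(X)+\nabla_{\mathcal B}V_N(X)\cdot u+\tfrac12|\mathsf Ru|^2,\qquad\mathsf R=(A_++C\delta)^{1/2}. \tag{6.1}$$

**Step 1: the bulk particles.** On $[-\delta,\delta]^n$, define
$$f(u)=\exp\Big(-\frac{u\cdot\mathsf Ru}{2h}\Big),\qquad \xi(u)=\prod_{a=1}^n\cos\frac{\pi u_a}{2\delta},\qquad\Phi=\frac{f\xi}{\|f\xi\|_{L^2}},$$
and extend $\Phi$ by zero. Let $\langle\cdot\rangle$ denote expectation under $\Phi^2\,du$.

This measure is even. It is also the product of a log-concave function and a Gaussian of covariance $\frac h2\mathsf R^{-1}$. By the Brascamp–Lieb inequality [BL], its covariance is at most $\frac h2\mathsf R^{-1}$. Hence
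$$\langle u\rangle=0,\qquad\langle|\mathsf Ru|^2\rangle\le\frac h2\operatorname{Tr}\mathsf R. \tag{6.2}$$

Since $\xi$ vanishes on the boundary of the cube, integration by parts gives
$$\int|\nabla(f\xi)|^2=\int\xi^2|\nabla f|^2-\int f^2\xi\,\Delta\xi .$$
Moreover $-\Delta\xi=\frac{n\pi^2}{4\delta^2}\xi$ and $|\nabla f|=h^{-1}|\mathsf Ru|\,f$. Thus
$$\frac{h^2}2\int|\nabla\Phi|^2=\frac12\langle|\mathsf Ru|^2\rangle+\frac{n\pi^2h^2}{8\delta^2}.$$
Combining this with (6.1) and (6.2), we obtain
$$\frac{h^2}2\int|\nabla\Phi|^2+\langle V_N(X+u)\rangle\le V_N(X)+\frac h2\operatorname{Tr}\mathsf R+\frac{Ch^2N}{\delta^2}. \tag{6.3}$$
By Lemma 2.3,
$$\frac12\operatorname{Tr}\mathsf R\le\frac12\operatorname{Tr}\sqrt{A_+}+C\sqrt\delta\,N\le NZ_N(X)+C\sqrt\delta\,N .$$

**Step 2: the boundary particles and antisymmetry.** For each $i\notin\mathcal B$, choose a cube of side $2\delta$ contained in $\Omega\cap B(x_i,r_0/4)$. This is possible for small $h$. Put particle $i$ in the Dirichlet ground state of that cube, and take the product of these states with $\Phi$.

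This adds at most $Ch^2N/\delta^2$ to the kinetic energy in (6.3). By Lemma 2.2(4) and (2.2), it changes the potential energy by at most $CN^{1-1/d}(\log N)^2$, which is $o(N)$.

In the resulting state, particle $i$ is confined to $\Omega\cap B(x_i,r_0/4)$, and these sets are disjoint. We give all the particles the same spin and antisymmetrize, or symmetrize in the case of bosons. The $N!$ terms have disjoint supports, so after normalization the energy is unchanged. Therefore
$$E_N(h)\le V_N(X)+hN\,Z_N(X)+CN\Big(h\sqrt\delta+\frac{h^2}{\delta^2}\Big)+o(N).$$
Both terms in parentheses equal $h^{6/5}$, and the last term is absorbed for $N\ge N_0(h)$. ∎
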